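\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\interior}{int}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}

\title[Birkhoff sections of genus at most one]{Birkhoff sections of genus at most one\\ for all geodesic flows of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of every closed Riemannian surface has an embedded Birkhoff section of genus at most one, and of genus zero if the surface is not orientable. No assumption is made on the metric. We also prove that there is always a Birkhoff section with at most sixteen boundary components, and an embedded one with two boundary components if the Euler characteristic is negative. The main tool is a surgery along annuli foliated by convex curves, which does not change the genus of a surface of section.
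\end{abstract}

\maketitle

\section{Introduction}

Consider the flow of a non-singular vector field on a closed connected 3-manifold. A \emph{surface of section} is an immersion of a compact surface $\Sigma$ that maps $\partial\Sigma$ to closed orbits and embeds $\interior(\Sigma)$, transversely to the flow, in the complement of these orbits. It is a \emph{Birkhoff section} if it meets all orbit segments of some fixed length, and it is \emph{embedded} if the immersion is injective. Each connected component of a Birkhoff section is again a Birkhoff section, since the return map permutes the components cyclically.

In this paper $(M,g)$ is a closed connected surface with a $C^\infty$ Riemannian metric, $\pi:SM\to M$ is its unit tangent bundle, and $\phi_t$ is its geodesic flow. We ask how simple a Birkhoff section of $\phi_t$ can be.

For orientable $M$, Birkhoff \cite{Bir} found an annulus in positive curvature and a section of genus one in negative curvature; see also \cite{Fri,Bru}. Contreras, Knieper, Mazzucchelli and Schulz \cite[Th.~A]{CKMS} obtained a section of genus one on orientable surfaces of positive genus, assuming that there is no contractible simple closed geodesic without conjugate points. The corresponding result on $S^2$ is due to Bangert \cite{Ban}. Birkhoff sections exist for generic Reeb flows \cite{CM,CDHR} and for generic geodesic flows \cite{CM}, \cite[Th.~D]{CKMS}. Finally, Alves and Mazzucchelli \cite[Th.~D]{AM} proved that they exist for every metric on an orientable surface. As they point out, their argument gives no control on the genus. Their bound on the number of boundary components is
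\[
8\max\{1,\mathrm{genus}(M)\}+\tfrac4\pi\,\mathrm{area}(M,g)\max(K_g),
\]
where $K_g$ is the Gaussian curvature.

Our first result gives the genus bound of \cite[Th.~A]{CKMS} for every metric and every closed surface.

\begin{MainThm}\label{A}
The geodesic flow of every closed connected Riemannian surface $(M,g)$ admits a connected embedded Birkhoff section whose genus is
\begin{itemize}
\item one, if $M$ is orientable and $M\neq S^2$;
\item at most one, if $M=S^2$;
\item zero, if $M$ is not orientable.
\end{itemize}
\end{MainThm}

The first value cannot be lowered: there is no Birkhoff section of genus zero for flat tori \cite{De1}, nor for orientable hyperbolic surfaces (see \cite[Sect.~3.2]{De2}). Our second result replaces the above bound on the number of boundary components by a universal constant.

\begin{MainThm}\label{B}
On every closed connected Riemannian surface $(M,g)$ there are at most four closed geodesics whose union meets every complete geodesic, and there is a Birkhoff section with at most sixteen boundary components. If $\chi(M)<0$, a single closed geodesic $\gamma$ suffices, and $\dot\gamma\cup-\dot\gamma$ is the boundary of an embedded Birkhoff section.
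\end{MainThm}

The two theorems produce different sections. We do not prove that the genus and the number of boundary components can be bounded simultaneously, as they are under the hypothesis of \cite[Th.~A]{CKMS}. We also do not know whether genus zero is always possible on $S^2$.

As in \cite{CKMS,AM}, we start from the Birkhoff annuli of some closed geodesics, and the difficulty comes from the geodesics that avoid them. Adding further Birkhoff annuli raises the genus. We use instead the vectors tangent to a foliation by convex curves that joins two closed geodesics. Twisting the section along such a foliation only punctures it, and each trapped geodesic is tangent to a leaf at its highest point. Convex foliations of disks appear in Fried's account of Birkhoff's construction \cite{Fri}, and the curve shortening flow was used to produce convex functions in \cite{BGL}. Our foliations of annuli are analogous to Gol\'e's ghost circles for twist maps \cite{Gol}.

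\subsection{Organization of the paper}
Section~\ref{s:prel} collects the facts that we need on the curve shortening flow. Section~\ref{s:geod} studies closed geodesics in annuli and disks. Section~\ref{s:constr} introduces the twisting and proves the two theorems.

\section{Preliminaries}\label{s:prel}

\subsection{The curve shortening flow}
A \emph{trajectory} is a maximal solution of the curve shortening flow starting at a smooth embedded circle, in $M$ or in a covering of $M$. We use the following results of Gage, Grayson and Angenent \cite{Gag,Gra,Ang}; see also \cite[Sect.~2.1]{CKMS}.
\begin{itemize}
\item[(F1)] A trajectory consists of embedded circles of non-increasing length, and depends continuously on its initial circle. If it stays in a compact set, then either it shrinks to a point in finite time, or it exists for all times and subconverges smoothly to a closed geodesic. Such a \emph{limit geodesic} is simple, or is the double cover of a one-sided simple closed geodesic.
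\item[(F2)] (Maximum principle.) A trajectory that starts disjoint from $\pi(K)$, with $K\subset SM$ compact and invariant, remains so. A trajectory cannot cross a circle whose curvature vector is nowhere zero and points towards it. If the curvature of the initial circle is nowhere zero, it remains so.
\item[(F3)] The number of intersections of two distinct trajectories does not increase, and drops at each tangency. The same holds for a trajectory and a geodesic arc whose endpoints it never meets.
\end{itemize}
We also use constantly that two tangent geodesics coincide.

Let $E_1,\dots,E_k$ be disjoint closed disks, and take an oriented embedded circle that crosses each of them along one arc. Sliding these arcs independently gives a family of embedded circles $\zeta_r$, $r\in[-1,1]^k$, which we call a \emph{sweep} of the disks. Each $\zeta_r$ meets each $\partial E_i$ at most twice. The disk $E_i$ lies entirely on the left of $\zeta_r$ if $r_i=-1$, and on its right if $r_i=1$.

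\begin{Lemma}\label{l:cube}
For $i=1,\dots,k$, let $L_i,R_i\subset[-1,1]^k$ be disjoint open sets containing the faces $r_i=-1$ and $r_i=1$ respectively. Then some point of the cube belongs to none of these $2k$ sets.
\end{Lemma}

\begin{proof}
Apply the Poincar\'e--Miranda theorem to the functions $d(\cdot,R_i^c)-d(\cdot,L_i^c)$.
\end{proof}

\begin{Lemma}\label{l:straight}
Consider finitely many embedded circles in $M$ with distinct non-zero classes in $H_1(M;\Z/2)$. Assume that any two are disjoint or cross transversely exactly once, and that no three intersect pairwise. Then the configuration is isotopic to one made of simple closed geodesics.
\end{Lemma}

\begin{proof}
Let all the circles flow. By (F3) and parity the intersection numbers are constant, so no tangency or triple point occurs. Along a common subsequence, the circles converge to closed geodesics. These are simple and distinct because of their homology classes, hence pairwise transverse.
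\end{proof}

A \emph{web} is a finite union $\Gamma$ of closed geodesics, each of which crosses itself or another one transversely. Its \emph{trapped set} is
\[
T(\Gamma)=\{v\in SM\mid \pi(\phi_t(v))\notin\Gamma\text{ for all }t\in\R\}.
\]
A complete geodesic that meets $\Gamma$ crosses it transversely somewhere. Hence $T(\Gamma)$ is compact, and a closed geodesic that is a limit of circles disjoint from $\Gamma$ is itself disjoint from $\Gamma$. The next lemma is a form of \cite[Th.~3.4]{CKMS}.

\begin{Lemma}\label{l:face}
If a component $U$ of $M\setminus\Gamma$ is an open disk and meets $\pi(T(\Gamma))$, then $U$ contains a simple closed geodesic.
\end{Lemma}

\begin{proof}
Take a circle in $U$ surrounding $U\cap\pi(T(\Gamma))$. By (F2) its trajectory keeps separating this set from $\Gamma$, so it does not shrink to a point. A limit geodesic lies in $U$.
\end{proof}

\subsection{Collars}
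The following construction is familiar from minimal surface theory, see e.g.\ \cite{BBN}.

\begin{Lemma}\label{l:collar}
A two-sided simple closed geodesic $\zeta$ is a leaf of a smooth foliation by circles of a neighborhood of $\zeta$, each leaf of which is a geodesic or has nowhere zero curvature.
\end{Lemma}

\begin{proof}
Let $k(u)$ be the curvature of the normal graph of a function $u$ on $\zeta$. Its linearization at $0$ is $Ju=u''+K_gu$. Let $\mu$ be the largest eigenvalue of $J$, with eigenfunction $\varphi>0$. If $\mu\ne0$, use the graphs of $t\varphi$, whose curvature is $t\mu\varphi+O(t^2)$.

If $\mu=0$, then $\ker J=\R\varphi$. The map $(u,h)\mapsto(k(u)-h,\int u\varphi)$, with $h\in\R$, therefore has invertible differential at $(0,0)$. This gives a smooth family $u_t$ with constant curvature and $\int u_t\varphi=t$. The derivative $\partial_tu_t|_{t=0}$ is a positive multiple of $\varphi$, so the graphs form a foliation.
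\end{proof}

We fix such a \emph{collar} for every two-sided simple closed geodesic. A one-sided one has a single side, which we foliate by applying the lemma in the orientation cover.

A side of $\zeta$ is \emph{attracting} (resp.\ \emph{repelling}) if all nearby leaves on that side have non-zero curvature vector pointing towards (resp.\ away from) $\zeta$. If no nearby leaf is a geodesic, one of the two holds. On an attracting side, a thin half-collar cannot be left by trajectories, by (F2). It contains no closed geodesic other than $\zeta$, as one sees at a point of such a geodesic lying on the outermost leaf.

\section{Closed geodesics in annuli and disks}\label{s:geod}

We recall from \cite[Lemma~3.6]{CKMS} that every closed oriented Riemannian surface has a constant $a_0>0$ with the following property: if two simple closed geodesics bound an annulus of area at most $a_0$, the ratio of their lengths is at most $9/2$. Therefore a nested family of disjoint simple closed geodesics in a compact annulus or disk has bounded length. In particular,
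\begin{equation}\label{e:compact}
\text{every sequence in it subconverges smoothly to a simple closed geodesic.}
\end{equation}

\subsection{Bands}

\begin{Definition}
A \emph{band} is a compact annulus with a smooth submersion $y$ onto $[0,1]$ whose level sets, called leaves, are circles with the following properties. The leaves $y=0$ and $y=1$ are the boundary circles and are geodesics. Every other leaf is a geodesic or has nowhere zero curvature vector pointing towards increasing $y$. The band is \emph{strict} if no interior leaf is a geodesic.
\end{Definition}

If a geodesic is tangent to a non-geodesic leaf, then $y$ has a non-degenerate local maximum along it at that point. In a strict band, the first variation formula shows that the leaf $y=0$ is strictly longer than the leaf $y=1$.

A \emph{crossed annulus} $(A,\beta)$ consists of the following data. The compact annulus $A$ is a component of the surface obtained by cutting $M$ along one or two disjoint simple closed geodesics. Its boundary circles are labeled $\partial_-A$ (the bottom) and $\partial_+A$ (the top). The set $\beta$ is a non-empty finite union of disjoint simple geodesic arcs joining $\partial_-A$ to $\partial_+A$.

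An essential embedded circle in $A$ is \emph{taut} if it meets each arc of $\beta$ once, transversely. By (F2) and (F3), the trajectory of a taut circle stays in $A$ and stays taut, and its limit geodesics are taut.

Choose a maximal family $\FF$ of pairwise disjoint taut closed geodesics that contains $\partial_\pm A$. A limit of members of $\FF$ is taut and crosses no member. By \eqref{e:compact} and maximality, $\FF$ is therefore compact. A \emph{gap} is the compact annulus between two consecutive members.

\begin{Lemma}\label{l:gap}
Every gap is a strict band whose leaves are taut. Near the boundary of the gap, the leaves are those of the collars.
\end{Lemma}

We call a gap \emph{ascending} if $y=1$ is its top, and \emph{descending} otherwise.

\begin{proof}
The boundary circles $\zeta_0,\zeta_1$ are the only taut closed geodesics in the gap. Nearby collar leaves are taut, so the inner side of each $\zeta_i$ is attracting or repelling.

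Suppose both are attracting, and join $\zeta_0$ to $\zeta_1$ by a path of taut circles in the gap. The trajectory of each of these circles enters exactly one of the two half-collars. This splits the parameter interval into two non-empty open sets, which is absurd. So we may assume that $\zeta_0$ is repelling.

Let a nearby leaf $\Lambda$ of its collar flow. By (F2) the trajectory has nowhere zero curvature and moves strictly away from $\zeta_0$. It must converge to $\zeta_1$, and thus it smoothly foliates the region between $\Lambda$ and $\zeta_1$. By (F2) again, $\zeta_1$ is not repelling, so it is attracting.

We now have three overlapping foliations: the collar of $\zeta_0$, the trajectory, and the collar of $\zeta_1$. Write them as level sets of submersions $u_0,u_1,u_2$ that decrease towards $\zeta_1$. In the interior of the gap, the Hessian of $u_i$ is positive on $\ker du_i$.

For $i=0$ and then $i=1$, we glue $u_i$ to $u_{i+1}$ as follows. Choose a compact annulus $R_i$ in the interior of the overlap, bounded by collar leaves and containing a whole level set of $u_i$ in its interior. We take $R_0\cap R_1=\varnothing$. After replacing $u_i,u_{i+1}$ with $e^{\lambda u_i},e^{\lambda u_{i+1}}$ for large $\lambda$, both have positive definite Hessian on $R_i$. Next, replace $u_i$ with $C(u_i-c)$, where $c$ is its value on the chosen level set and $C$ is large. Then $u_i-u_{i+1}$ is larger than $1$ on the component of $\partial R_i$ nearer to $\zeta_0$, and smaller than $-1$ on the other one.

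Let $\rho$ be a smooth convex function with $\rho(t)=|t|/2$ for $|t|\geq1$. The function
\[
\tfrac12(u_i+u_{i+1})+\rho(u_i-u_{i+1})
\]
has positive definite Hessian on $R_i$, and interpolates from $u_i$ to $u_{i+1}$.

We obtain a function $u$ on the gap that is constant and regular on each boundary circle. Its critical points lie in $R_0\cup R_1$ and are non-degenerate minima. By the Poincar\'e--Hopf theorem there are none. An affine function of $-u$ is the required $y$. Finally, along an arc of $\beta$ crossing the gap, $y$ goes from $0$ to $1$ and its only possible critical points are non-degenerate local maxima. So there are none, and the leaves are taut.
\end{proof}

\begin{Lemma}\label{l:top}
Let $K\subset SM$ be a compact invariant set such that $\pi(K)$ meets $\interior(A)$ and is disjoint from $\beta\cup\partial_+A$. Then there is an ascending gap whose bottom meets $\pi(K)$, and which has an interior leaf tangent to a vector of $K$.
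\end{Lemma}

\begin{proof}
Let $\zeta$ be the lowest member of $\FF$ with no point of $\pi(K)\cap A$ strictly above it. Then $\zeta\neq\partial_-A$. Moreover $\zeta$ is disjoint from $\pi(K)$. This is assumed if $\zeta=\partial_+A$; otherwise a common point would be a tangency and would give $\zeta\subset\pi(K)$, although $\zeta$ meets $\beta$.

Hence $\zeta$ is the top of a gap whose interior meets $\pi(K)$. The highest leaf of this gap that meets $\pi(K)$ is an interior leaf, and it is touched from below by a geodesic of $K$. So the gap is ascending. If its bottom did not meet $\pi(K)$, the same argument for the lowest leaf would show that it is descending.
\end{proof}

\subsection{Disks}
A \emph{geodesic disk} is a closed disk in $M$ bounded by a simple closed geodesic. It is a \emph{cap} if its interior does not contain $\pi(K)$ for any non-empty compact invariant set $K$.

\begin{Lemma}\label{l:cap}
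Every geodesic disk contains a cap.
\end{Lemma}

\begin{proof}
By \eqref{e:compact} and Zorn's lemma it contains a minimal geodesic disk $E$. There is no simple closed geodesic in $\interior(E)$, so the inner side of $\partial E$ is attracting or repelling.

Suppose it is attracting. Join a collar leaf to a tiny circle by a path of embedded circles in $\interior(E)$. Each trajectory either shrinks to a point or becomes an essential circle of the half-collar. The first alternative is an open condition, as it means that the length falls below that of all closed geodesics. The second one is open too. They are mutually exclusive and both occur, a contradiction.

So the side is repelling. If $\pi(K)\subset\interior(E)$, the trajectory of a collar leaf surrounding $\pi(K)$ has a limit geodesic in $\interior(E)$, again a contradiction.
\end{proof}

The next two lemmas are only needed for Theorem~\ref{B}. The first one adapts an argument of Pestov and Ionin \cite{PI}.

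\begin{Lemma}\label{l:net}
There is a finite set $P\subset M$ that meets the interior of every geodesic disk.
\end{Lemma}

\begin{proof}
Fix $r_0>0$ smaller than the focal distance of every geodesic. It suffices to show that each geodesic disk $D$ contains a ball of radius $r_0$. Suppose not. Then each inward normal to $\partial D$ reaches its cut point within distance $r_0$, before any focal point. This cut point is therefore reached by a second minimizing normal segment. Call the feet of two minimizing normal segments with a common endpoint \emph{partners}. The normal exponential map is a local diffeomorphism on $\partial D\times[0,r_0]$, so the distance between partners is bounded away from zero.

Let $I\subset\partial D$ be an arc between two partners. Minimizing segments do not cross, so the midpoint of $I$ has a partner in $I$. Iterating gives arbitrarily close partners, a contradiction.
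\end{proof}

\begin{Lemma}\label{l:long}
Let $W$ be either $M$, with $\chi(M)\leq0$, or a crossed annulus. Let $a\in\pi_1(W)$ be non-trivial and orientation preserving. Some closed geodesic of $W$, freely homotopic to a positive power of $a$, meets the boundary of every geodesic disk in $W$.
\end{Lemma}

\begin{proof}
If there are no geodesic disks, take a shortest loop in the class of $a$. Otherwise, for each $p\in P$ lying in a geodesic disk of $W$, choose one such disk $E_p$. For large $m$, the cylinder $Z=\widetilde W/\langle a^m\rangle$ contains pairwise disjoint lifts $\widetilde E_p$. Let $\tilde p\in\widetilde E_p$ be the lift of $p$. Take a sweep $\zeta_r$ of these lifts by essential circles of $Z$.

Let $L_p$ (resp.\ $R_p$) be the set of parameters whose trajectory, at some time, has entirely on its left (resp.\ right) \emph{some} lift of a geodesic disk containing $\tilde p$. These sets are open and contain opposite faces of the cube. They are disjoint, because both conditions persist in time by (F2), and $\tilde p$ cannot be on both sides of a circle.

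By Lemma~\ref{l:cube}, some trajectory meets at all times every lifted geodesic disk that contains one of the points $\tilde p$. Its length is bounded, so it stays in a compact set. A limit geodesic meets all these disks, and being essential it meets their boundaries. By Lemma~\ref{l:net}, every geodesic disk of $W$ has a lift among them.
\end{proof}

\section{Construction of Birkhoff sections}\label{s:constr}

\subsection{Fried surgery}\label{ss:Fried}
Let $\Gamma$ be a web. The set $\pi^{-1}(\Gamma)$ is the union of the Birkhoff annuli of its closed geodesics. Fried surgery \cite{Fri}, described in \cite[Sect.~4.1]{CKMS}, resolves their intersections by a cut-and-paste that respects the coorientation given by the flow. It is local, so $M$ need not be orientable. The result is a surface of section $\Sigma(\Gamma)$ such that:
\begin{itemize}
\item it coincides with $\pi^{-1}(\Gamma)$ outside an arbitrarily small neighborhood of the fibers over the crossing points of $\Gamma$;
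\item its boundary covers twice each of the orbits $\pm\dot\gamma$, for $\gamma$ a closed geodesic of $\Gamma$;
\item it meets $\phi_{(-1,1)}(v)$ for every $v\in\pi^{-1}(\Gamma)$.
\end{itemize}

We call $\Gamma$ \emph{even} if it is zero in $H_1(M;\Z/2)$, that is, if $M\setminus\Gamma$ has a checkerboard coloring. The surgery preserves mod 2 intersection numbers with loops that avoid the boundary orbits, so the coloring induces one of $SM\setminus\Sigma(\Gamma)$. Let $\Sigma^+(\Gamma)$ be the union of the components of $\Sigma(\Gamma)$ across which the flow enters the white region. Over each edge of $\Gamma$, it is the rectangle of vectors pointing to the white side. Its boundary thus covers each orbit $\pm\dot\gamma$ once, and $\Sigma^+(\Gamma)$ is embedded. This is the Birkhoff--Brunella surface of \cite{Bru,CD}.

Suppose moreover that $\Gamma$ is connected and consists of $n$ simple closed geodesics, with $V$ double points and no triple points. There are then $2V$ rectangles. At each of the $4V$ corners of $M\setminus\Gamma$, the two adjacent rectangles are glued along a quarter of a fiber. Hence $\Sigma^+(\Gamma)$ is connected and has Euler characteristic $-2V$. It has $2n$ boundary components, and it is orientable because it is transverse to a Reeb flow. Therefore
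\begin{equation}\label{e:genus}
\mathrm{genus}(\Sigma^+(\Gamma))=1+V-n.
\end{equation}

\subsection{Twisting along bands}

\begin{Prop}\label{p:twist}
Let $\Gamma$ be a web and let $B_1,\dots,B_k\subset M$, $k\geq0$, be disjoint embedded bands. Assume that each $\Gamma\cap B_i$ is a non-empty union of disjoint arcs transverse to the leaves. Assume also that every complete geodesic disjoint from $\Gamma$ is tangent to a non-geodesic leaf of some $B_i$. Then there is a Birkhoff section diffeomorphic to $\Sigma(\Gamma)$ with finitely many open disks removed, and equal to $\Sigma(\Gamma)$ if $k=0$.

If moreover $\Gamma$ is even and each $\Gamma\cap B_i$ consists of two arcs, there is an embedded Birkhoff section diffeomorphic to $\Sigma^+(\Gamma)$ with $4k$ open disks removed.
\end{Prop}

\begin{proof}
We perform the Fried surgery away from the bands, and set $\Sigma=\Sigma(\Gamma)$. We modify $\Sigma$ in $2k$ disjoint solid tori, one for each band and each orientation of its leaves.

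\emph{Step 1: coordinates.} Fix a band and an orientation. Choose coordinates $(x,y)$ near the band, with $x\in\R/\Z$ increasing along the leaves, in which the arcs of $\Gamma$ are given by $x=x_j$. Let $\theta$ be the angle from $\partial_x$ to a unit vector, counted positively towards increasing $y$, and put $z=y+i\theta$. For small $\delta>0$ consider the solid torus
\[
\NN=\R/\Z\times Q\subset SM,\qquad Q=\{-\delta\leq y\leq1+\delta,\ |\theta|\leq\delta\}.
\]
We denote by a dot the derivative along the flow. On $\NN$ we have $\dot x\geq c>0$, and $\Sigma\cap\NN$ is the union of the disks $x=x_j$. The circles $z=0$ and $z=1$ are closed orbits, so $\dot z=O(|z(1-z)|)$. For $0\leq y\leq1$,
\begin{equation}\label{e:zdot}
\dot z=-i\kappa(x,y)+O(|\theta|),
\end{equation}
where $\kappa\geq0$ is the curvature of the leaves.

On $Q\setminus\{0,1\}$ let $\psi=\arg\frac{z}{1-z}\in(-\pi,\pi]$. It vanishes exactly on the segment $(0,1)$, and
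\[
\dot\psi=\mathrm{Im}\frac{\dot z}{z(1-z)},\qquad \sin\psi=\frac{\theta}{|z(1-z)|}.
\]
In particular $\dot\psi$ is bounded. We claim that, for some constant $C$,
\begin{equation}\label{e:psi}
\dot\psi\leq C|\psi|.
\end{equation}
If $y\notin[0,1]$, then $|\psi|>\pi/2$ and this is clear. If $y\in[0,1]$, then $\mathrm{Re}(z(1-z))=y(1-y)+\theta^2>0$. So the first term in \eqref{e:zdot} contributes a non-positive amount to $\dot\psi$, while the second contributes $O(|\sin\psi|)$.

\emph{Step 2: the twist.} Let $\epsilon\in(0,1)$. Since $\int d\psi/|\psi|$ diverges at $0$, there is a smooth function $f\geq0$ with $\int f=1$, $|\psi|f(\psi)\leq\epsilon$, and arbitrarily small support around $0$. We take the support so small that $f\circ\psi$ vanishes near $\partial Q$. Fix, independently of $\epsilon$ and $f$, a smooth $\eta:Q\to[0,1]$ equal to $1$ near $\{0,1\}$ and to $0$ near $\partial Q$. Put
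\[
a_0=\int_{-\pi}^{\psi}f,\qquad b=\frac{\psi+\pi}{2\pi}-a_0,\qquad a=a_0+\epsilon\eta b\pmod 1 .
\]
Then $b$ is a smooth real function on $Q\setminus\{0,1\}$ with $|b|\leq1$. The map $a:Q\setminus\{0,1\}\to\R/\Z$ is smooth and vanishes near $\partial Q$. By \eqref{e:psi},
\[
\dot a=(1-\epsilon\eta)f(\psi)\dot\psi+\frac{\epsilon\eta}{2\pi}\dot\psi+\epsilon b\dot\eta\leq C'\epsilon,
\]
with $C'$ independent of $\epsilon$ and $f$. We choose $\epsilon$ so that $F:=x-a(z)$ satisfies $\dot F\geq c/2$.

Replace each disk $x=x_j$ by the closure of the graph $F=x_j$. The graphs are disjoint, are transverse to the flow, and agree with the disks near $\partial\NN$. Near $z=0$ we have $a=h(\psi)$ for a circle diffeomorphism $h$. In the coordinates $(x,\frac z{1-z})$, the closure of the graph is there the helicoid
\[
(r,\psi)\mapsto(x_j+h(\psi),re^{i\psi}),\qquad r\geq0.
\]
This is a smooth embedded surface whose boundary is the orbit $z=0$. The same holds near $z=1$, with the coordinate $\frac{1-z}z$.

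Doing this in all the solid tori gives a surface of section $\Sigma'$. It is obtained from $\Sigma$ by replacing two points of each disk with boundary circles.

\emph{Step 3: $\Sigma'$ is a Birkhoff section.} Let $v\in\NN$ lie on $\Sigma$ or be tangent to a non-geodesic leaf. We claim that $\phi_{[-2/c,2/c]}(v)$ meets $\Sigma'$. This holds if the orbit stays in $\NN$ for a time $2/c$ before or after $v$, because $\dot F\geq c/2$ and the orbits $z=0,1$ lie in $\Sigma'$.

Otherwise $v$ lies on a subsegment in $\NN$ with both endpoints on $\partial\NN$. This subsegment is not tangent to a geodesic leaf. Hence it meets $\{\psi=0\}$ only where $\kappa>0$, and there $\psi$ decreases. If this happens $m$ times, the total variation of a lift of $a$ is $-m$. So $F$ starts at the same value as $x$, and increases by $m$ more than $x$ does. If $m\geq1$, or if $x$ takes a value $x_j$, then $F$ takes a value $x_j$. This proves the claim.

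It now suffices to show that every sufficiently long geodesic segment meets $\Gamma$ or is tangent to a non-geodesic leaf. Otherwise, take longer and longer segments doing neither, and a limit of their central tangent vectors. The resulting complete geodesic does not cross $\Gamma$ transversely, so it avoids $\Gamma$. By hypothesis it is tangent to a non-geodesic leaf. Such a tangency is a non-degenerate maximum of $y$, so it persists for nearby geodesics, a contradiction.

Under the additional hypothesis, exactly one of the two disks in each solid torus belongs to $\Sigma^+(\Gamma)$. The part of $\Sigma'$ coming from $\Sigma^+(\Gamma)$ then covers each new boundary orbit once, and so it is embedded. It is a union of components of $\Sigma'$, hence a Birkhoff section.
\end{proof}

Let $(A,\beta)$ be a crossed annulus with a chosen maximal family $\FF$. We say that it is \emph{adapted} to a web $\Gamma$ if:
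\begin{itemize}
\item $\beta$ consists of two arcs, and the preimage of $\Gamma$ in $A$ is the union of $\beta$ and possibly of some boundary circles;
\item $A$ maps injectively to $M$ outside the boundary circles that are mapped into $\Gamma$;
\item if $\partial_+A$ is mapped into $\Gamma$, it is not the top of an ascending gap.
\end{itemize}

\begin{Lemma}\label{l:criterion}
Let $\Gamma$ be a connected even web made of $n$ simple closed geodesics, with $V$ double points and no triple points. Consider finitely many adapted annuli (possibly none), pairwise disjoint outside $\Gamma$. Assume that, for the closure $K$ of each orbit in $T(\Gamma)$, there is one of them, $A$, such that $\pi(K)$ meets $\interior(A)$ and avoids $\partial_+A$. Then there is a connected embedded Birkhoff section of genus $1+V-n$.
\end{Lemma}

\begin{proof}
Let $v\in T(\Gamma)$, with orbit closure $K$, and consider the ascending gap given by Lemma~\ref{l:top}. Its bottom meets $\pi(K)$, so it is not contained in $\Gamma$. Neither is its top, since the annulus is adapted. Thus the gap is embedded in $M$ and meets $\Gamma$ in two arcs.

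A vector of $K$ is tangent to an interior leaf. Such tangencies persist, so the geodesic of $v$ is tangent to an interior leaf, and so are the geodesics of all nearby vectors. By compactness, finitely many gaps suffice for the whole of $T(\Gamma)$.

If two of these gaps are adjacent, their foliations fit together smoothly, because both agree with the collar of the common geodesic. Merging adjacent gaps gives disjoint bands. We conclude by Proposition~\ref{p:twist} and \eqref{e:genus}.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
We use two topological models.

On the orientable surface of genus $G\geq2$, take a hyperelliptic double cover of $S^2$ and a circle through its $2G+2$ branch points. The arcs between consecutive branch points lift to circles $\gamma_0,\dots,\gamma_{2G+1}$. Their union is even and has $V=n$. Put $C=\gamma_2\cup\dots\cup\gamma_{2G}$. The complement of $\gamma_0\cup C$ consists of two open annuli.

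For the non-orientable surface with $h\geq2$ crosscaps, plumb a chain of $h+1$ strips with cores $\gamma_0,\dots,\gamma_h$. The first and the last are M\"obius strips and the others are annuli. The radical of the mod 2 intersection form is spanned by $\gamma_0+\dots+\gamma_h$, so there are two boundary circles. Capping them off gives the required surface. The union of the cores is even and has $V=n-1$. Put $C=\gamma_2\cup\dots\cup\gamma_h$. The complement of $\gamma_0\cup C$ consists of two disks glued along the two edges of $\gamma_1$. It has two ends, so it is an open annulus.

In both models, each of the open annuli has one end on $\gamma_0$ and the other on $C$, and is crossed by two arcs of the remaining curves. By Lemma~\ref{l:straight}, we may assume that all the $\gamma_i$ are geodesics. In each of the following cases we verify the hypotheses of Lemma~\ref{l:criterion}.

\medskip\noindent\emph{Case 1: $\chi(M)<0$.}
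Let $\Gamma$ be the union of the $\gamma_i$. Here $C$ is itself a web. Let $U$ be one of the open annuli, and suppose that the compact set $Y=U\cap\pi(T(\Gamma))$ is not empty. Choose a circle in $U$ that meets each of the two arcs once and separates $Y$ from $C$. Its trajectory keeps these properties.

A limit geodesic $\zeta$ is disjoint from the web $C$. It lies on the side of $Y$ opposite to $\gamma_0$, and so it is contained in $U$. It meets each arc once. It is disjoint from $Y$, since it neither crosses a trapped geodesic nor is one. The part of $U$ between $\gamma_0$ and $\zeta$ is an adapted annulus with top $\zeta$, and it contains $Y$ in its interior. Lemma~\ref{l:criterion} gives genus one if $M$ is orientable, and zero otherwise.

\medskip\noindent\emph{Case 2: the Klein bottle.}
Take the model with $h=2$. Cutting along $\gamma_1$ gives an annulus crossed by $\gamma_0$ and $\gamma_2$. Choose a maximal family $\FF$. Replace $\gamma_1$ by a longest member of $\FF$, and cut along this new curve instead. The new $\gamma_1$ is not the top of an ascending gap, since the bottom of that gap would be longer. So the annulus is adapted to $\gamma_0\cup\gamma_1\cup\gamma_2$, and we obtain genus zero.

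\medskip\noindent\emph{Case 3: the torus.}
Lemma~\ref{l:straight} gives simple closed geodesics $\alpha,\alpha'$ that cross once. When we cut the torus along a simple closed geodesic, every maximal family has an interior member. Indeed, otherwise the annulus would be a strict band with boundary circles of equal length. Cutting along $\alpha'$, we thus find a simple closed geodesic $\alpha''$ that is disjoint from $\alpha'$ and crosses $\alpha$ once.

Now cut along $\alpha$, use $\alpha'$ and $\alpha''$ as crossing arcs, and choose a maximal family $\FF$. Let $c$ be a longest member, and cut along $c$ instead of $\alpha$. We take $\Gamma=\alpha'\cup\alpha''\cup c\cup c'$ for another member $c'$. This is an even web with $n=V=4$.

If some member $c'\neq c$ is not the top of an ascending gap, we choose it. The two annuli bounded by $c\cup c'$ are then adapted. Otherwise we choose any $c'\ne c$, and then $T(\Gamma)=\varnothing$. Indeed, a trapped orbit and Lemma~\ref{l:top}, applied upside down, would give a descending gap whose top is different from $c$. In both situations we obtain genus one.

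\medskip\noindent\emph{Case 4: the sphere.}
There is a simple closed geodesic with conjugate points. If no simple closed geodesic is disjoint from it, its Birkhoff annulus is a Birkhoff section by Bangert's theorem. For both facts see \cite[Th.~C and Remark~1.1]{CKMS}.

Otherwise Lemma~\ref{l:cap} gives two disjoint caps $E_1,E_2$. We need a simple closed geodesic $\gamma$ that crosses each $\partial E_i$ exactly twice. This is \cite[Th.~C]{AM}; here is a short proof. Take a sweep of $E_1,E_2$. Let $L_i$ (resp.\ $R_i$) be the set of parameters whose trajectory eventually has $E_i$ entirely on its left (resp.\ right). By Lemma~\ref{l:cube}, some trajectory meets both caps at all times. It cannot shrink to a point, and by (F3) a limit geodesic is the required $\gamma$.

The annulus between the caps is crossed by two arcs of $\gamma$. Let $c$ be a longest member of a maximal family, and put $\Gamma=\gamma\cup c$, so that $n=V=2$. The curve $c$ cuts the annulus into at most two annuli. They are adapted, if we take $c$ as the top of each. The closure of a trapped geodesic lies on one side of $c$. It is not contained in the interior of a cap, and it is not tangent to $\partial E_i$, which meets $\gamma$. So it meets the interior of one of these annuli, and we obtain genus one.

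\medskip\noindent\emph{Case 5: the projective plane.}
We first find one-sided simple closed geodesics $\gamma_0,\gamma_1$ that cross once, with $\gamma_0$ not attracting. Let $\gamma$ be a shortest non-contractible loop; it is simple and one-sided. Two distinct such loops cross exactly once, by the usual exchange of arcs. So we are done unless $\gamma$ is attracting or is the only shortest loop.

If $\gamma$ is attracting, let $\OO$ be the set of one-sided embedded circles in a thin collar of $\gamma$. Otherwise let $\OO$ be the set of those of length less than $\mathrm{length}(\gamma)+\delta$. For small $\delta$, these lie in a M\"obius neighborhood of $\gamma$ by the Arzel\`a--Ascoli theorem. In either case $\OO$ is open, and contains the trajectories and the limit geodesics of its elements. Once oriented, its elements form two disjoint open sets $\OO_\pm$, according to their homotopy class in the M\"obius neighborhood.

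Identify $\gamma$ with a projective line, and rotate it about one of its points. This gives a path from $\gamma$ to its reverse through circles that cross $\gamma$ once. Let $r$ be a boundary point of the open set of parameters whose trajectory enters $\OO_+$. The trajectory of $r$ enters neither $\OO_+$ nor $\OO_-$. So a limit geodesic $\gamma_0$ of it is not in $\OO$, and it crosses $\gamma$ once. If $\gamma_0$ were attracting, it would be the limit geodesic of all nearby trajectories, and hence would lie in $\OO$. Thus $\gamma_0$ and $\gamma_1=\gamma$ are as required.

The web $\Gamma=\gamma_0\cup\gamma_1$ is even, with $n=2$ and $V=1$. If $T(\Gamma)=\varnothing$, we are done. Otherwise, by Lemmas~\ref{l:face} and~\ref{l:cap}, the disk $M\setminus\gamma_0$ contains a cap $E$. Take a sweep of $E$ by circles that cross $\gamma_0$ once. By (F3) their trajectories keep crossing $\gamma_0$ once, so they divide the disk into a left and a right part. As in Case 4, Lemma~\ref{l:cube} gives a one-sided simple closed geodesic that crosses $\gamma_0$ once and $\partial E$ twice. We take it as the new $\gamma_1$.

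Consider the annulus whose bottom is $\partial E$ and whose top is the double cover of $\gamma_0$. It is adapted, because $\gamma_0$ is not attracting. As in Case 4, the closure of every trapped geodesic meets its interior. We obtain genus zero. \qed

\subsection{Proof of Theorem~\ref{B}}
Suppose that $\Gamma$ is a web whose complement is a union of open disks and contains no simple closed geodesic. Then $T(\Gamma)=\varnothing$ by Lemma~\ref{l:face}, and $\Sigma(\Gamma)$ is a Birkhoff section by Proposition~\ref{p:twist} with $k=0$. It has at most four boundary components for each closed geodesic of $\Gamma$. It remains to find $\Gamma$.

Let $\chi(M)<0$, and fix an auxiliary hyperbolic metric. Choose $a_1,a_2\in\pi_1(M)$ whose hyperbolic closed geodesics have distinct images, the first of them filling $M$. Put $a=a_1^{2N}a_2^{2N}$, which is trivial in mod 2 homology and hence preserves orientation. For large $N$, the hyperbolic geodesic of $a$ consists of one long stretch close to each of the two geodesics, joined by transitions of bounded length. So $a$ is primitive and filling.

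Let $\gamma$ be the primitive closed geodesic underlying the one given by Lemma~\ref{l:long}. Since $a$ is primitive, $\gamma$ is homotopic to a power of $a$. It is therefore even, and it meets every non-contractible loop. In particular it crosses itself, and its complement is a union of open disks. These disks contain no simple closed geodesic, by Lemma~\ref{l:long}. So $\Sigma^+(\gamma)$ is an embedded Birkhoff section with boundary $\dot\gamma\cup-\dot\gamma$.

If $\chi(M)=0$, apply Lemma~\ref{l:long} to two independent translations in $\pi_1(M)$. The two resulting closed geodesics cross each other, and their union meets every non-contractible loop. This union is the required $\Gamma$.

If $\chi(M)>0$, we return to Cases 4 and 5. When no cap was needed there, we found at most two closed geodesics that meet every complete geodesic, and a Birkhoff section with at most four boundary components. Otherwise, start from the web $\gamma\cup\partial E_1\cup\partial E_2$ on the sphere, or $\gamma_0\cup\gamma_1\cup\partial E$ on the projective plane. Add the closed geodesic given by Lemma~\ref{l:long} for the annulus outside the caps. The resulting web is connected, and its complement is a union of open disks. A simple closed geodesic in one of these disks would lie in the interior of a cap, or would bound a geodesic disk in the annulus. Both are impossible. \qed

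\end{document}
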